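\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,stmaryrd,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\ii}[1]{\llbracket #1\rrbracket}

\title{Two phase transitions for Brownian line ensembles with area tilts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study stationary ensembles of infinitely many non-intersecting Brownian curves in which the $k$-th curve carries an arbitrary area tilt $A_k\ge0$, with $A_1>0$. We prove that such an ensemble exists if and only if $\sum_k k^{-1}(A_1+\dots+A_k)^{-2/3}<\infty$. The partial sums of this series give, up to universal constants, the variance of the top curve among $N$ curves above a wall. For $A_k=k^\alpha$ we find a second transition. If $-1<\alpha<1/2$, the stationary ensemble is unique up to an independent vertical shift, and it is the limit of the centered finite ensembles. If $\alpha>1/2$, there is an infinite-dimensional family of stationary ensembles. No exact formulas are used. The case $\alpha=0$ gives a short new proof of the characterization of the Airy line ensemble predicted by Okounkov and Sheffield and established by Aggarwal and Huang.
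\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

\subsection{Background and motivation}
Ordered random curves that pay for the area beneath them are effective models for the level lines of low-temperature interfaces. Such a model is specified by the price $A_k$ that the $k$-th curve from the top pays per unit area. Two choices have been studied in depth.

Constant tilts model the steps next to a crystal facet. With $N$ curves above a wall they lead to the Dyson Ferrari--Spohn diffusion of \cite{IVW}. Ferrari and Shlosman \cite{FS} showed that its centered top curve converges to the $\mathrm{Airy}_2$ process as $N\to\infty$, and Dimitrov and Serio \cite{DS} showed that the whole ensemble converges to the Airy line ensemble of \cite{CH}. Aggarwal and Huang \cite{AH} proved, as a consequence of a stronger characterization, that up to a vertical shift this is the only stationary ensemble with its Gibbs property. That confirmed a prediction of Okounkov and Sheffield. These results rest on determinantal formulas or on comparison with Dyson Brownian motion, and both tools require equal tilts.

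Geometric tilts $A_k=\mathfrak a\mathfrak b^{k-1}$ with $\mathfrak b>1$ model the solid-on-solid surface above a wall. Here the curves remain tight without centering \cite{CIW1,CIW2}. The limiting ensemble, its characterization and its correlations are studied in \cite{DLZ,CG,BCG,GW}. The arguments use the fact that deleting the top curve amounts to a Brownian rescaling of the tilts.

Dimitrov and Serio formulated the Gibbs property for an arbitrary sequence of tilts, in a form that does not refer to a wall \cite[Definition 2.4]{DS}. This raises the two basic questions about any Gibbs specification: does it have a stationary Gibbs state, and is that state unique? To our knowledge neither has been answered beyond the two cases above. We answer the first for every sequence of tilts. We answer the second for all tilts with sublinear partial sums, and for all power laws except one critical exponent.

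\subsection{Ensembles with general area tilts}
Throughout, $\vec A=(A_k)_{k\ge1}$ satisfies $A_1>0$ and $A_k\ge0$. We write $\ii{a,b}=[a,b]\cap\mathbb Z$ and
\[
P_k=A_1+\dots+A_k,\qquad \Sigma_N=\sum_{k=1}^N\frac1{kP_k^{2/3}}.
\]
We call $P_k$ the \emph{pressure} on the $k$-th gap.

\begin{definition}\label{def}
An \emph{$\vec A$-ensemble} is a random sequence $Y_1>Y_2>\cdots$ of continuous functions on $\R$ with the following Gibbs property. For every $k$ and $a<b$, given the values of $Y$ outside $\ii{1,k}\times(a,b)$, the curves $Y_1,\dots,Y_k$ on $[a,b]$ are independent standard Brownian bridges, conditioned to stay ordered and above $Y_{k+1}$, and reweighted by $\exp(-\sum_{i\le k}A_i\int_a^bY_i)$. It is \emph{stationary} if its law is invariant under time shifts.
\end{definition}

The finite version is defined as follows. Let $\psi>0$ be the normalized ground state, and $E_0$ the lowest eigenvalue, of
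\[
\mathsf H=-\tfrac12\Delta+\sum_{k\le N}A_kx_k\qquad\text{on }\{x_1>\dots>x_N>0\},
\]
with Dirichlet boundary conditions. Let $X^N$ be the stationary diffusion with generator $\frac12\Delta+\nabla\log\psi\cdot\nabla$ and one-time density $\psi^2$, and put $X^N_{N+1}=0$. By the Feynman--Kac formula, $X^N$ has the above Gibbs property for $k\le N$. It is the limit as $T\to\infty$ of $N$ tilted ordered bridges above a wall on $[-T,T]$ with fixed endpoints. For $A_k\equiv1/2$ it is the Dyson Ferrari--Spohn diffusion.

\subsection{Main results}
Convergence of ensembles always means weak convergence in the topology of uniform convergence on compact sets.

\begin{theorem}\label{T1}
There are universal constants $c,C>0$ such that for all $\vec A$ and $N$,
\[
c\sum_{k\le N}P_k^{-1/3}\le \E X^N_1(0)\le C\sum_{k\le N}P_k^{-1/3},\qquad c\,\Sigma_N\le\Var X^N_1(0)\le C\,\Sigma_N .
\]
A stationary $\vec A$-ensemble exists if and only if $\Sigma_\infty<\infty$.
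\end{theorem}

For example, geometric tilts with $\mathfrak b<1$ give a variance of order $\log N$ and no stationary ensemble. If $P_k\asymp(\log k)^\gamma$, one exists exactly when $\gamma>3/2$.

\begin{theorem}\label{T2}
Assume one of the following:
\begin{enumerate}
\item[(a)] $\Sigma_\infty<\infty$ and $\liminf_k P_k/k=0$;
\item[(b)] $A_k=k^\alpha$ with $0\le\alpha<1/2$.
\end{enumerate}
Then $X^N-\E X^N_1(0)$ converges to a stationary ergodic $\vec A$-ensemble $\mathcal X$. Every stationary $\vec A$-ensemble has the law of $\mathcal X+\zeta$, where $\zeta$ is a real random variable independent of $\mathcal X$.
\end{theorem}

No moment or growth assumption is made on the ensembles being classified. The exponent $1/2$ is sharp.

\begin{theorem}\label{T3}
Let $A_k=k^\alpha$ with $\alpha>1/2$. There are constants $z_j$ with the following property. For every stationary process $f$ with $C^2$ paths and $|f''|\le1/2$, there is a stationary $\vec A$-ensemble $Y$, defined jointly with a copy of $f$, such that for each $t$,
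\[
Y_{2^j}(t)-z_j\longrightarrow f(t)\quad\text{almost surely as }j\to\infty .
\]
\end{theorem}

Thus for $A_k=k^\alpha$ there is no stationary ensemble if $\alpha\le-1$, exactly one up to shifts if $-1<\alpha<1/2$, and an infinite-dimensional family if $\alpha>1/2$. For $1/2<\alpha\le2$ we have $z_j\to-\infty$, so the ensemble remembers the shape of a floor that is infinitely far below it. We do not decide the case $\alpha=1/2$, and we do not claim that Theorem \ref{T3} lists all stationary ensembles. For $\alpha=0$, a rescaled Airy line ensemble is a stationary $\vec A$-ensemble \cite{CH,DS}, so Theorem \ref{T2} recovers the stationary case of \cite{AH}.

The thresholds can be explained as follows. The $k$-th gap has size $P_k^{-1/3}$ and acts as a spring of stiffness $P_k^{4/3}$. In such an elastic medium, the curves with index of order $k$ contribute $P_k^{-2/3}$ to the variance of the top curve. They also smooth out what lies below them over times of order $kP_k^{-2/3}$, which diverges exactly when $\alpha<1/2$.

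Section \ref{s3} proves the estimates on $X^N$. The upper bound on the variance combines the Brascamp--Lieb inequality \cite{BL} with a dynamical bound on the Hessian of $\log\psi$, in the spirit of \cite{Bor,HS}. The lower bound is a ground state Mermin--Wagner argument as in \cite{PS}. Section \ref{s4} treats sublinear pressures by coupling Langevin dynamics, as Funaki and Spohn \cite{FuS} did for gradient fields. The $L^1$ inequality used there is related to the gap monotonicity of \cite{AH}. Section \ref{s5} proves Theorem \ref{T2}. Following Sheffield \cite{She}, we compare two ensembles through the unbounded regions where one exceeds the other. If the ensembles differ, there is a positive density of such regions. Barriers built from exact symmetries, chained by a planar argument reminiscent of Serrin's \cite{Ser}, show that there is no room for so many. Section \ref{s6} proves Theorem \ref{T3}.

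\section{Line ensembles and area tilts}\label{s2}
This section collects general facts about the Gibbs property. Tilts are allowed to depend continuously on time here.

\subsection{Symmetries, monotonicity and limits}\label{s21}
We use two exact symmetries.
\begin{enumerate}
\item[(S1)] Adding a $C^2$ function $h$ to all curves changes the tilts to $A_k+h''$. This follows from the Cameron--Martin theorem, as in \cite[Section 2.2]{DS}.
\item[(S2)] If $\lambda>0$ is affine on an interval and $\theta'=\lambda^{-2}$, then $\lambda(t)Y(\theta(t))$ has tilts $\lambda(t)^{-3}A_k$ there. Indeed, $\theta(t)-\theta(s)=(t-s)/(\lambda(s)\lambda(t))$, so a computation of means and covariances shows that this map takes Brownian bridges to Brownian bridges.
\end{enumerate}

Let $D$ be a finite union of sets $\{k\}\times(a,b)$ with endpoints on a common grid. The conditional law of an ensemble on $D$, given the rest, is the limit (with moments) as $\Gamma\to\infty$ and then $\delta\to0$ of the measure on a time grid of mesh $\delta$ with density proportional to
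\[
\exp\Big(-\delta\sum_{k,t}\Big[\tfrac12(\nabla_\delta y_k)^2+A_ky_k+\tfrac\Gamma2(y_{k+1}-y_k)_+^2\Big]\Big).
\]
Here $\nabla_\delta$ and $\Delta_\delta$ denote difference quotients in $t$. This measure is invariant for the dynamics
\begin{equation}\label{lang}
dy_k=(\Delta_\delta y_k-A_k+p_k-p_{k-1})\,d\sigma+\sqrt{2/\delta}\,dB_{k,t},\qquad p_k=\Gamma(y_{k+1}-y_k)_+,\quad p_0=0 .
\end{equation}
Solutions driven by the same noise contract and preserve order. This gives the usual \emph{monotonicity} (compare \cite{CH,CIW1}): the law on $D$ increases stochastically when the boundary data are raised or the tilts are lowered. The law on $D$ is also a log-concave perturbation of independent bridges. By \cite[Theorem 5.1]{BL}, centered second and fourth moments of linear functionals are therefore at most those of the free bridges.

For a stationary ensemble, a shift-invariant event is almost surely determined by the curves outside any bounded time interval. Hence conditioning on such an event, or passing to ergodic components, preserves the Gibbs property.

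\begin{lemma}\label{limit}
Suppose the top $N$ curves of $Y^N$ have the Gibbs property with tilts $\vec A$ on $[-N,N]$. Then every limit point of $(Y^N)$ is an $\vec A$-ensemble.
\end{lemma}
\begin{proof}
Fix $k,t$ and a smooth $\phi\ge0$ supported in $[t-1,t+1]$ with $\phi(t)=1$. Let $B_R$ be the event that the top $k$ curves are bounded by $R$ on that interval. Adding $a\phi$ to these curves, with $a\in[0,1]$, preserves the order and changes the density on $B_R$ by a bounded factor. So $g=Y^N_k(t)-Y^N_{k+1}(t)$ satisfies $\PP(g<\epsilon,B_R)\le C_R\PP(a\le g<a+\epsilon)$. Averaging over $a$ bounds this by $C_R\epsilon$. A limit point is therefore strictly ordered at each fixed time. The resampling kernel of Definition \ref{def} is weakly continuous in the floor and in strictly ordered endpoints, so the resampling identity passes to the limit. That identity implies strict ordering at all times.
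\end{proof}

\subsection{A comparison principle}
We extend ensembles to the half-plane $[1,\infty)\times\R$ by linear interpolation in the index. A \emph{box} is a set $[k_1,k_2]\times[t_1,t_2]$ with integer $k_1,k_2$. Its boundary is taken relative to the half-plane, so it does not include the side on row $1$.

\begin{lemma}\label{compare}
Suppose that in a box $R$, given everything outside, $Y$ and $Z$ are independent and have the Gibbs property, and that the tilts of $Z$ are at most those of $Y$. Let $O$ be the union of the components of $\{Y>Z\}\cap R$ that meet $\partial R$. For every $\epsilon>0$ there is, on an extended probability space, a copy $\tilde Z$ of $Z$ such that with probability at least $1-\epsilon$ we have $Y\le\tilde Z+\epsilon$ at all points of $R\setminus O$ on integer rows.
\end{lemma}
\begin{proof}
Cut the rows of $R$ into closed cells along a time grid of mesh $\delta$. Call a cell high if $Y-Z>\epsilon$ somewhere on it. Reveal both ensembles outside $R$, on all cells meeting $\partial R$, and recursively on all cells adjacent, horizontally or vertically, to a revealed high cell. Let $D$ be the unrevealed region. It takes finitely many values and is determined by the revealed data. So, given those data, both ensembles have their Gibbs laws on $D$, with boundary data satisfying $Y\le Z+\epsilon$. By monotonicity we can resample $Z$ on $D$ to obtain a copy $\tilde Z$ with $Y\le\tilde Z+\epsilon$ outside the revealed high cells. For small $\delta$, with probability at least $1-\epsilon$ every high cell lies in $\{Y>Z\}$. The revealed high cells then lie in $O$.
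\end{proof}

\section{Estimates for the finite ensembles}\label{s3}
In this section we estimate the means and variances of $X=X^N$. We write $g_k=x_k-x_{k+1}$ with $x_{N+1}=0$, so that the potential in $\mathsf H$ equals $\sum_kP_kg_k$. We put $\mathsf L=\mathsf H-E_0$, and recall that $\langle F\psi,\mathsf LF\psi\rangle=\frac12\E|\nabla F|^2$. The function $\psi$ and the finite-dimensional laws of $X$ are log-concave \cite[Section 6]{BL}. Both $\psi$ and $\nabla\psi$ decay exponentially in $L^2$.

\subsection{The gaps}
For $I=\ii{a,b}\subset\ii{1,N}$, let $e(I)$ be the infimum, over normalized $\Psi\in H^1_0((0,\infty)^I)$, of
\[
\frac12\sum_{i=a}^{(b+1)\wedge N}\|(\partial_{g_i}-\partial_{g_{i-1}})\Psi\|^2+\sum_{k\in I}P_k\int g_k\Psi^2 .
\]
Derivatives in absent variables are zero, and $e(\emptyset)=0$. Since $\partial_{x_i}=\partial_{g_i}-\partial_{g_{i-1}}$, we have $E_0=e(\ii{1,N})$. Three facts will be used.
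\begin{enumerate}
\item[(E1)] $e(I\cup J)\le e(I)+e(J)$ for adjacent disjoint intervals. To see this, use a product trial function. The cross term vanishes because $\int\Psi\,\partial\Psi=0$.
\item[(E2)] $e(\{k\})\le3P_k^{2/3}$, since the lowest Dirichlet eigenvalue of $-\partial_g^2+g$ is less than $3$.
\item[(E3)] In the quadratic form of $\mathsf H$, the kinetic terms of the particles $a,\dots,(b+1)\wedge N$ and the potential terms of the gaps in $I$ add up to at least $e(I)\|\Psi\|^2$. To see this, freeze the other particles and, if $b<N$, discard the kinetic energy of the center of mass.
\end{enumerate}

\begin{lemma}\label{gaps}
For $k\le N$ and $\Psi$ in the form domain,
\begin{equation}\label{form}
\langle\Psi,\mathsf L\Psi\rangle\ge\tfrac12\|\partial_{x_k}\Psi\|^2+\langle\Psi,(P_kg_k-6P_k^{2/3})\Psi\rangle .
\end{equation}
Consequently $\|\partial_{x_k}\psi\|^2\le12P_k^{2/3}$, and $\bar g=P_k^{1/3}g_k$ satisfies $\E\bar g^2+\E\bar g^{-5/2}\le C$ with $C$ universal. In particular $\E g_k\asymp P_k^{-1/3}$.
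\end{lemma}
\begin{proof}
By (E1) and (E2), $E_0\le e(\ii{1,k-2})+e(\ii{k+1,N})+6P_k^{2/3}$. Applying (E3) to these two intervals gives \eqref{form}. Taking $\Psi=\psi$ bounds $\|\partial_{x_k}\psi\|$. Taking $\Psi=F(\bar g)\psi$ and using Hardy's inequality in $x_k$ gives
\[
\E\Big[\Big(\frac1{8\bar g^2}+\bar g-6\Big)F(\bar g)^2\Big]\le\E F'(\bar g)^2 .
\]
The choices $F=1$ and $F(z)=\sqrt{1+z}$ bound $\E\bar g^{-2}$ and $\E\bar g^2$. The choice $F(z)=(z+\delta)^{-1/4}$ with $\delta\downarrow0$ gives $\E\bar g^{-5/2}\le96\,\E\bar g^{-1/2}$.
\end{proof}

\begin{lemma}\label{profile}
There is $c_*>0$ such that, if $A_k=k^\alpha$ with $\alpha\ge0$, $N\ge5n$ and $n/4\le k<k'\le4n$, then
\[
\E(X_k-X_{k'})=c_*\sum_{i=k}^{k'-1}P_i^{-1/3}+O\big(P_n^{-1/3}(n^{1/5}+(k'-k)n^{-1/10})\big).
\]
\end{lemma}
\begin{proof}
Let $e_j$ be the value of $e(I)$ for $j$ gaps with unit pressures and $N\notin I$. As in (E1) and (E3), $e_{i+j}\le e_i+e_j\le e_{i+j+1}$. Hence $e_*j\le e_j\le e_*(j+1)$ for some $e_*>0$. Let $I\subset[n/4,4n]$ be an interval of $j=\lfloor n^{1/5}\rfloor$ gaps, and let $P$ be one of its pressures. By scaling and monotonicity in the pressures, $e(I)=P^{2/3}(e_*j+O(1))$.

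Multiply the pressures in $I$ by $s>0$, and call the new ground energy $E_0(s)$. Cutting at the two gaps bordering $I$ gives $E_0(s)-E_0=(s^{2/3}-1)e(I)+O(P^{2/3})$. Using $\psi$ as a trial function gives $E_0(s)-E_0\le(s-1)\sum_IP_i\E g_i$. With $s=1\pm j^{-1/2}$ we obtain
\[
\sum_{i\in I}\E g_i=\tfrac23e_*jP^{-1/3}(1+O(j^{-1/2})).
\]
Now sum over such intervals, and use Lemma \ref{gaps} for the remaining gaps.
\end{proof}

\subsection{Upper bound on the variance}
\begin{proposition}\label{upper}
With a universal constant $C$, for all $m\le N$,
\[
\Var X_m(0)\le C\Big(P_m^{-2/3}\log(m+1)+\sum_{i=m}^Ni^{-1}P_i^{-2/3}\Big).
\]
\end{proposition}

Let $M=-\nabla^2\log\psi\ge0$. The potential is linear, so differentiating the eigenvalue equation twice gives $(\frac12\Delta+\nabla\log\psi\cdot\nabla)M=M^2$. Start $X$ at $x$, fix $u(0)\in\R^N$, and solve $\dot u=-M(X(t))u$. Then $|u(t)|\le|u(0)|$. By It\^o's formula, $u^TM(X)u+\int_0^t|\dot u|^2$ is a nonnegative local martingale, so
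\begin{equation}\label{riccati}
\E_x\int_0^\infty|\dot u|^2\le u(0)^TM(x)u(0).
\end{equation}
The next lemma shows that $u_k-u_{k+1}$ cannot be large unless $\dot u$ is. This is the spring between neighboring curves.

\begin{lemma}\label{spring}
Suppose $k<N$ and $1\le P_k\le P_{k+1}<2$, and put $v=u_k-u_{k+1}$. There are functionals $W_{t,r}\ge0$ of $X$, not depending on $u(0)$, such that for almost every $x$,
\[
\E_x|v(t)|\le\E_x\int_t^\infty|\dot v(r)|\,W_{t,r}\,dr .
\]
Under the stationary law, $\E W_{t,r}^2\le Ce^{-c(r-t)}$ with universal constants.
\end{lemma}
\begin{proof}
Write $g=g_k$ and $G=\{s:g(s)\le30,\ g(s+1)\le30\}$. Let $\mathcal H_s$ be generated by the other curves, by $X_k+X_{k+1}$, and by $g$ outside $(s,s+1)$. We first show that on the event $\{s\in G\}$,
\begin{equation}\label{local}
|v(s)|\le C\,\E_x\Big[\int_s^{s+1}\frac{|\dot v|}{g}\,\Big|\,\mathcal H_s\Big].
\end{equation}

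Measure time from $s$ and condition on $\mathcal H_s$. Then $g$ is a Brownian bridge of variance $2$, weighted by $e^{-\vartheta\int g}$ with $|\vartheta|=|A_k-A_{k+1}|/2\le1$, and conditioned on $0<g<U$ for a given continuous $U>0$. Its drift at $(r,y)$ is $2\partial_y\log(Z\Pi)$. Here $Z(r,y)$ is the heat kernel to the endpoint $y_1\le30$, killed at $0$, and $\Pi(r,y)$ is the expectation of $e^{-\vartheta\int_r^1g}\mathbf 1\{g<U\}$ under the corresponding Bessel bridge. For $r\le1/2$,
\[
2\partial_y\log Z=-\frac y{1-r}+\frac{y_1}{1-r}\coth\frac{yy_1}{2(1-r)}\le\frac2y+60 .
\]
The middle expression decreases in $y$ for all $r<1$. So Bessel bridges from $y<y'$ can be coupled with $0\le g'-g\le y'-y$, which gives $\partial_y\log\Pi\le1$. Thus the drift of $g$ is at most $2/y+62$ up to time $1/2$.

Let $h=e^{-F}/y$, where $F=\Lambda(\sqrt y+y^2)/(\frac12-r)$. Then $\partial_yh<0$, and for a large absolute constant $\Lambda$,
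\[
\big(\partial_r+\partial_y^2+(2/y+62)\partial_y\big)h=\big(F_y^2-F_r-F_{yy}-62F_y-62/y\big)h\ge0 .
\]
Let $T_\epsilon$ be the hitting time of $\epsilon$ by $g$. Since $h\le1/y$ and $h$ vanishes at $r=1/2$, It\^o's formula for $|v|h$ gives, under the conditional law,
\[
|v(0)|\,h(0,g(0))\le\E\int_0^{1/2}\frac{|\dot v|}{g}+\epsilon^{-1}\E\big[|v(T_\epsilon)|;\,T_\epsilon<\tfrac12\big].
\]

We claim that the last term tends to $0$. Since $Z(r,\epsilon)=O(\epsilon)$, it is at most a constant, depending on the conditioning, times
\[
\E^{\mathrm{BM}}\big[|v(T_\epsilon)|;\ T_\epsilon<\tfrac12,\ g<U\text{ on }[0,T_\epsilon]\big].
\]
Now $g$ is a free Brownian motion, and $u$ solves the same equation along the resulting path. If the event holds for all $\epsilon$, the path converges at time $T_0$ to an interior point of the face $\{g_k=0\}$. Near such a point $\psi/g_k$ is smooth and positive, by boundary regularity and Hopf's lemma. Hence $\dot v=-2v/g^2+O(1)$. Since $\int^{T_0}g^{-2}=\infty$ almost surely, $v(T_\epsilon)\to0$. Bounded convergence proves the claim, and \eqref{local} follows.

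Next let $G_t=\{s\in G:s\ge t,\ |G\cap[t,s-1]|<1\}$ and $L_t=\sup G_t-t$. Then $\{s\in G_t\}\in\mathcal H_s$. By \eqref{form} and Feynman--Kac, $\E\exp\int_0^\ell g\le e^{12\ell}$ under the stationary law. If $|G\cap[0,\ell]|<1$, then $\int_0^{\ell+1}g\ge15(\ell-1)$. So $L_t$ has a universal exponential tail and $|G_t|\ge1$. Therefore
\[
|v(t)|\le\int_t^{t+L_t}|\dot v|+\int_{G_t}|v(s)|\,ds .
\]
By \eqref{local} we may take $W_{t,r}=C(1+1/g(r))\mathbf 1\{r\le t+L_t+1\}$. Its second moment is bounded as claimed by H\"older's inequality and $\E g^{-5/2}\le C$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{upper}]
Split $\ii{m,N}$ into the maximal blocks $\ii{a,b}$ on which $\lfloor\log_2P_k\rfloor$ is constant. Then $X_m=\sum(X_a-X_b)+\sum g_b$, with sums over blocks. By Lemma \ref{gaps}, the second sum has $L^2$ norm at most $CP_m^{-1/3}$.

Consider one block, rescaled so that its pressures lie in $[1,2)$. For $a\le k<b$, put $v_k=u_k-u_{k+1}$, $d_k=\min(k-a+1,b-k)$ and $\Theta_k(t)=e^{-t/d_k}$. Put $\Theta_{a-1}=\Theta_b=0$. Integration by parts gives
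\[
u_a(0)-u_b(0)=-\sum_{k=a}^{b-1}\int_0^\infty\dot\Theta_kv_k-\sum_{k=a}^b\int_0^\infty(\Theta_k-\Theta_{k-1})\dot u_k .
\]
A direct computation gives $\sum_k\int[\dot\Theta_k^2+(\Theta_k-\Theta_{k-1})^2]\le C\log(b+1)$. Take $\E_x$, apply Lemma \ref{spring} to the first sum, and use Cauchy--Schwarz. By Young's inequality, $\E\int(\int_0^r|\dot\Theta_k(t)|W_{t,r}dt)^2dr\le C\int\dot\Theta_k^2$. After undoing the scaling we get
\[
(u_a(0)-u_b(0))^2\le R_b(x)\,\E_x\int_0^\infty\sum_{k=a}^b\dot u_k^2,\qquad\E R_b\le CP_b^{-2/3}\log(b+1),
\]
where $R_b$ does not depend on $u(0)$.

The blocks are disjoint, so \eqref{riccati} gives $(\sum(u_a-u_b))^2\le(\sum R_b(x))\,u^TM(x)u$ for all $u\in\R^N$. The Brascamp--Lieb inequality \cite[Theorem 4.1]{BL} for the density $\psi^2$ says that $\Var(w\cdot X(0))\le\frac12\E\sup_u(w\cdot u)^2/u^TMu$. Hence $\Var\sum(X_a-X_b)\le\frac12\sum\E R_b$. To finish, use $\log(b+1)\le\log(m+1)+\sum_{i=m}^b1/i$, and the bound $\sum_{b\ge i}P_b^{-2/3}\le CP_i^{-2/3}$ for the sum over block ends.
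\end{proof}

Since $X$ is reversible, the forward--backward martingale decomposition \cite{LZ} gives, for every $\ell>0$,
\begin{equation}\label{LZ}
X_k(t)-X_k(0)=\tfrac12(B(t)+\tilde B(t)),\qquad0\le t\le\ell,
\end{equation}
where $B$ and $\tilde B$ are dependent standard Brownian motions.

\begin{corollary}\label{rigid}
Suppose $P_k\ge k/2$ for all $k$. For large $n$, with probability at least $1-e^{-n^c}$ we have $|X_k(t)-\E X_k(0)|\le n^{-1/4}$ for all $k\le N+1$ in $[n/4,4n]$ and all $|t|\le n^3$.
\end{corollary}
\begin{proof}
Each $X_k(t)$ is log-concave with standard deviation $O(n^{-1/3}\sqrt{\log n})$, so it has exponential tails on that scale. Take a union bound over a time grid of mesh $1/n$, and use \eqref{LZ} between grid points.
\end{proof}

\subsection{Lower bound on the variance}
\begin{proposition}\label{lower}
With universal constants, $\Var X_1(0)\ge c\Sigma_N$. Moreover, for each $m$ there is $t=t(m,\vec A)$ such that for all $N\ge m$,
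\[
\Var(X_1(t)-X_1(0))\ge c\Sigma_m-CP_1^{-2/3}.
\]
\end{proposition}
\begin{proof}
Call $n\in\{1,3,9,\dots\}$ good if $3n\le m$ and $P_{3n}\le2P_n$, and let $S=\sum_{n\text{ good}}P_n^{-2/3}$. The remaining scales contribute a geometric series, so $\Sigma_m\le C(S+P_1^{-2/3})$. For good $n$ put
\[
\chi_k=(1-|k-2n|/n)_+,\qquad D_n=\sum_k\chi_k\big(g_k\partial_{g_k}+\tfrac12\big).
\]
The dilation $e^{sD_n}$ is unitary and preserves the Dirichlet condition. The energy of $e^{sD_n}\psi$ is
\[
\frac12\sum_i\big\|e^{s\chi_i}\partial_{x_i}\psi+(e^{s\chi_i}-e^{s\chi_{i-1}})\partial_{g_{i-1}}\psi\big\|^2+\sum_kP_ke^{-s\chi_k}\E g_k,
\]
which is minimal at $s=0$. Since $\partial_{g_i}=\sum_{j\le i}\partial_{x_j}$, Lemma \ref{gaps} gives $\|\partial_{g_i}\psi\|\le CiP_i^{1/3}$. As $|\chi_i-\chi_{i-1}|\le1/n$, the second derivative of the energy at $s=0$ is at most $CnP_n^{2/3}$. By lower semicontinuity of the form, $\|\mathsf L^{1/2}D_n\psi\|^2\le CnP_n^{2/3}$.

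Put $\xi_i=\sum_{k\ge i}\chi_kg_k$. Integration by parts gives $\langle F\psi,D_n\psi\rangle=-\frac12\E[\xi\cdot\nabla F]$. Hence $\|\mathsf L^{-1/2}D_n\psi\|^2\le\frac12\E|\xi|^2\le Cn^3P_n^{-2/3}$.

Let $\Phi_n=n^{-1}P_n^{-1/3}D_n\psi$ and $\Phi=\sum_{n\text{ good}}\Phi_n$. For $n\le n'$,
\[
|\langle\Phi_n,\Phi_{n'}\rangle|\le\|\mathsf L^{-1/2}\Phi_n\|\,\|\mathsf L^{1/2}\Phi_{n'}\|\le CP_n^{-2/3}(n/n')^{1/2}.
\]
So $\|\Phi\|^2\le CS$. On the other hand, $\Psi=(x_1-\E X_1)\psi$ satisfies $|\langle\Psi,\Phi\rangle|\ge cS$, because $\E g_k\ge cP_k^{-1/3}$. Using $(1-e^{-z})^{-1}\le1+1/z$, we get
\[
c^2S^2\le\langle\Psi,(1-e^{-t\mathsf L})\Psi\rangle\big(\|\Phi\|^2+t^{-1}\|\mathsf L^{-1/2}\Phi\|^2\big).
\]
The first factor equals $\frac12\Var(X_1(t)-X_1(0))$, and $\|\mathsf L^{-1/2}\Phi\|$ is bounded uniformly in $N$. This proves the second assertion. The first follows from the case $m=N$ and the uncertainty inequality $\Var X_1(0)\ge\frac14\|\partial_{x_1}\psi\|^{-2}\ge cP_1^{-2/3}$.
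\end{proof}

\section{Proof of Theorem \ref{T1}}\label{s4}
In this section we couple two arbitrary stationary ensembles, and then prove the existence criterion.

\subsection{A coupling for small pressures}
\begin{lemma}\label{coupling}
Let $Y,Y'$ be stationary ensembles with at least $K+1$ curves, whose top $K$ curves have the Gibbs property with tilts $\vec A$. Let $\Lambda>0$ and $\pi(z)=(z\wedge\Lambda)\vee(-\Lambda)$. There is a coupling in which $u=Y-Y'$ satisfies, with $C$ universal,
\[
\E\big(\pi(u_k(t))-\pi(u_k(0))\big)^2\le C\Lambda kt^2P_K/K\qquad\text{for all }k\le K,\ t\in\R .
\]
\end{lemma}
\begin{proof}
Sample $Y,Y'$ independently outside $\ii{1,K}\times(-T,T)$. Inside, run two copies $y,y'$ of \eqref{lang} with these boundary data and the same noise, in their joint stationary law. Denote its expectation by $\E'$, and put
\[
\langle F\rangle=\delta\sum_t\frac{T-|t|}{T^2}\,\E'F(t),\qquad\text{so that}\qquad\langle\Delta_\delta F\rangle=\frac{\E'[F(T)+F(-T)-2F(0)]}{T^2}.
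\]
We write $\mathrm{err}$ for any quantity bounded by $C_KT^{-2}$ times the sum of $\Lambda$ and all $|y_i(\pm T)|$, $|y_i'(\pm T)|$, $|\E'y_i(0)|$, $|\E'y'_i(0)|$ with $i\le K$. Once the discretization is removed, $\mathrm{err}\to0$ in probability as $T\to\infty$. This holds because $Y,Y'$ are stationary and their conditional variances at time $0$ are at most $T/2$.

Let $u=y-y'$, $v_k=u_k-u_{k+1}$ and $J_k=p_k-p_k'$. Then
\begin{equation}\label{diff}
\partial_\sigma u_k=\Delta_\delta u_k+J_k-J_{k-1}.
\end{equation}
Since $p_k$ is a nonincreasing function of the $k$-th gap, $J_k\operatorname{sign}v_k=-|J_k|$. So for $k<K$,
\[
\partial_\sigma|v_k|\le\Delta_\delta|v_k|+|J_{k+1}|-2|J_k|+|J_{k-1}| .
\]
Apply $\langle\cdot\rangle$. The left side vanishes by stationarity, so $k\mapsto\langle|J_k|\rangle$ is convex up to $\mathrm{err}$. It vanishes at $k=0$. Summing \eqref{lang} over $k\le K$ gives $\langle p_K\rangle=P_K+\mathrm{err}$, and likewise for $p'_K$. Since $p_K,p_K'\ge0$, we conclude that
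\[
\langle|J_k|\rangle\le2kP_K/K+\mathrm{err}\qquad(k\le K).
\]

Let $\Xi(z)=\sqrt{\Lambda^2+z^2}$. Then $|\Xi'|\le1$ and $\Xi(b)-\Xi(a)-\Xi'(a)(b-a)\ge c\Lambda^{-1}(\pi(b)-\pi(a))^2$. Multiplying \eqref{diff} by $\Xi'(u_k)$ and applying $\langle\cdot\rangle$ gives
\[
\langle(\nabla_\delta\pi(u_k))^2\rangle\le C\Lambda(kP_K/K+\mathrm{err}).
\]
Shift time by a uniform point of $[-T/2,T/2]$ and apply Cauchy--Schwarz. Then remove the discretization and let $T\to\infty$, along subsequences. The limiting coupling has the marginals $Y,Y'$, and it satisfies the claimed bound because $\pi$ is bounded.
\end{proof}

\subsection{The existence criterion}
\begin{proof}[Proof of Theorem \ref{T1}]
The two-sided bounds follow from Lemma \ref{gaps} and Propositions \ref{upper} and \ref{lower}. If $\Sigma_\infty<\infty$, the same results and \eqref{LZ} show that $X^N-\E X^N_1(0)$ is tight. Its limit points are stationary $\vec A$-ensembles by Lemma \ref{limit}.

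Suppose now that $\Sigma_\infty=\infty$ and that $Y$ is a stationary $\vec A$-ensemble. Then $P_N\le\log^2N$ along a subsequence. Apply Lemma \ref{coupling} with $Y'=X^N-\E X_1^N(0)$, $K=N$ and $\Lambda=\log N$. Since $\Var X^N_1(0)=O(\log N)$, the truncation $\pi$ has no effect on $u_1(0)$ and $u_1(t)$ with probability tending to one. So for each $t$, along the subsequence, $X_1^N(t)-X^N_1(0)$ converges in law to $Y_1(t)-Y_1(0)$.

A log-concave variable with standard deviation $s$ has density at most $1/s$. By Proposition \ref{lower}, for a suitable $t$ the variable $Y_1(t)-Y_1(0)$ therefore has an arbitrarily small density. But these variables are tight in $t$ by stationarity, a contradiction.
\end{proof}

\section{Proof of Theorem \ref{T2}}\label{s5}
Throughout this section, $X$ is a fixed limit point of $X^N-\E X_1^N(0)$, $x_k=\E X_k(0)$, and $Y$ is any stationary $\vec A$-ensemble. Log-concavity gives uniform integrability, so Lemma \ref{profile}, Proposition \ref{upper} and Corollary \ref{rigid} also hold for $X$.

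\subsection{Reduction to increments, and case (a)}
It suffices to show that for every $Y$,
\begin{equation}\label{goal}
Y-Y_1(0)\overset{d}{=}X-X_1(0).
\end{equation}
Indeed, assume \eqref{goal}. The limit $\zeta(Y)=\lim_TT^{-1}\int_0^TY_1$ then exists, because it does for $X$. The law of $\mathcal X:=Y-\zeta(Y)$ does not depend on $Y$. Conditioning $Y$ on a shift-invariant event gives another stationary $\vec A$-ensemble. So $\mathcal X$ is independent of all such events, which shows that it is ergodic and independent of $\zeta(Y)$.

If $Y$ is any limit point of $X^N-\E X_1^N(0)$, then $\E\zeta(Y)=0$, and by independence $\Var\zeta(Y)\le\Var Y_k(0)$. This tends to $0$ as $k\to\infty$ by Proposition \ref{upper}, because $P_k^{-2/3}\log k\le C\sum_{i\ge\sqrt k}i^{-1}P_i^{-2/3}$. So every limit point equals $\mathcal X$ in law, and the theorem follows.

In case (a), apply Lemma \ref{coupling} to $Y$ and $X$ along a sequence with $P_K/K\to0$, taking $\Lambda=(K/P_K)^{1/2}$. In a limiting coupling, each $Y_k-X_k$ is constant in time. Moreover $\inf_t(Y_k-Y_{k+1})=0$ almost surely, since otherwise conditioning on the invariant event $\{\inf_t(Y_k-Y_{k+1})>\epsilon\}$ would contradict the Gibbs property. The same holds for $X$. So the constants do not depend on $k$, which proves \eqref{goal}.

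From now on we assume (b).

\subsection{Corridors}
Take $Y$ independent of $X$, and interpolate both to the half-plane.

\begin{lemma}\label{corridors}
Suppose \eqref{goal} fails. Then there are $b_0\in\R$ and $\eta,\rho>0$ such that, with positive probability, $\omega=Y-X-b_0$ has the following property. For all large $L$, at least $\rho L$ distinct components of $\{\omega>0\}$ contain an unbounded component of $\{\omega>\eta\}$ that meets $\{1\}\times[0,L]$.
\end{lemma}
We call these components of $\{\omega>0\}$ \emph{corridors}.
\begin{proof}
Work in an ergodic component of the pair $(Y,X)$. As in Section \ref{s21}, in any box the two ensembles are still conditionally independent and Gibbs. Let $b^+$ be the supremum of those $b$ for which $\{Y-X>b\}$ has an unbounded component. Let $b^-$ be the infimum of those $b$ for which $\{Y-X<b\}$ has one. Both are constants in $[-\infty,\infty]$.

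If $b>b^+$, the components of $\{Y-X>b\}$ that meet a given compact set have bounded union. Indeed, they are covered by finitely many components at a slightly lower level. Lemma \ref{compare} in large boxes then gives the stochastic domination $Y\preceq X+b$. Likewise $X+b\preceq Y$ for $b<b^-$. If $b^+\le b^-$, it follows that both are finite and equal, and that $Y\overset d=X+b^+$. This gives \eqref{goal} in that ergodic component.

So if \eqref{goal} fails, there are rational $b_0$ and $\eta>0$ such that $b^-<b_0<b_0+\eta<b^+$ on a set of ergodic components of positive measure. Fix such a component. For some integer $k$, with positive probability $(k,0)$ lies in an unbounded component of $\{\omega>\eta\}$. Adding a large smooth nonnegative bump to $Y_1,\dots,Y_{k-1}$ preserves the order, enlarges $\{\omega>\eta\}$, and yields an absolutely continuous law. So we may take $k=1$. Raising $X$ instead shows that with positive probability $(1,0)$ lies in an unbounded component of $\{\omega<0\}$.

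By the ergodic theorem, points of these two kinds alternate along row $1$ with positive frequency. Two points of the first kind with a point of the second kind between them lie in different components of $\{\omega>0\}$, since a path joining them would enclose an unbounded component of $\{\omega<0\}$.
\end{proof}

We will show that the conclusion of Lemma \ref{corridors} is impossible.

\subsection{Barriers}
Let $q=(1+\alpha)/3\in[\frac13,\frac12)$. For large $n$ define
\[
\mathfrak h=nP_n^{-1/3}\asymp n^{1-q},\qquad\mathfrak t=nP_n^{-2/3}\asymp n^{1-2q},\qquad r=n^{-\varepsilon},\qquad\varepsilon=\frac{1-2q}{100}.
\]
Note that $\varepsilon>0$ because $\alpha<1/2$. On the half-plane we use the coordinates
\[
\xi(k,t)=\Big(\sqrt{\frac{c_*}3}\,\frac k{rn},\ \frac t{r\mathfrak t}\Big),
\]
and all distances and discs refer to them. Let $\mathcal W=\{|k-n|\le n/\log n,\ |t|\le2n^2\}$. The next lemma says that in $\mathcal W$, the function $\omega$ obeys the maximum principle for the Laplacian in $\xi$.

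\begin{lemma}\label{barrier}
Fix $m_0>0$ and a quadratic polynomial $Q$ on $\R^2$ with $\Delta Q<0$. With probability tending to one, the following holds for all $p\in\mathcal W$, $m\in[m_0,r^5\mathfrak h]$ and $|h|\le\mathfrak h$. If $\omega(p)\ge h+m(Q(0)+1)$, then the component of $p$ in
$\{\omega>h+mQ(\xi-\xi(p))\}$
reaches the unit circle around $p$.
\end{lemma}
\begin{proof}
Fix $p=(k_0,t_0)$, $m$ and $h$. Let $R$ be a box that lies between the discs of radii $2$ and $4$ around $p$. Put $y=k/n$, $s=(t-t_0)/\mathfrak t$, and
\[
\gamma(y)=c_*\frac{1-y^{1-q}}{1-q},\qquad\mathcal L=\partial_s^2+\frac3{c_*}\,\partial_y\,y^{4q}\,\partial_y .
\]
Consider functions $\varphi=b(s)+a(s)\gamma(y)+d\gamma'(y)$, with $b$ quadratic, $a$ affine and $d\in\R$. Direct differentiation gives
\begin{equation}\label{Lphi}
\mathcal L\varphi=b''-3(1+\alpha)a(s)y^\alpha+d\,\alpha(1+\alpha)y^{\alpha-1}.
\end{equation}
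Since $\gamma'\gamma'''-(\gamma'')^2\neq0$, we can choose $\varphi$, with coefficients $O(r^{-2})$, to agree with $Q(\xi-\xi(p))$ to second order at $p$. On $R$ we then have
\[
\varphi=Q(\xi-\xi(p))+O(r),\qquad\mathcal L\varphi=r^{-2}(\Delta Q+o(1)).
\]

The three terms of $\varphi$ are produced by (S1), (S2) and a shift of the index. Let $X'$ be an independent copy of $X$, and put $\mu=m/\mathfrak h\le r^5$. Let $\lambda(t)=1+\mu a(s)$, $\theta(t)=\int_{t_0}^t\lambda^{-2}$ and $j=\lfloor\mu dn\rfloor$. Define
\[
Z_k(t)=x_n+\lambda(t)\big(X'_{k+j}(\theta(t))-x_n\big)+m\,b(s)+b_0+h+m/2 .
\]
In $R$, this ensemble has the Gibbs property with tilts $A'_k=\lambda^{-3}A_{k+j}+mb''/\mathfrak t^2$. We have $A_k=(1+\alpha)y^\alpha\mathfrak h\,\mathfrak t^{-2}(1+O(1/n))$. So a Taylor expansion and \eqref{Lphi} give
\[
A'_k-A_k=m\mathfrak t^{-2}\Big(\mathcal L\varphi+O\big(\mu r^{-4}+r^{-2}n^{-1}+(\mu n)^{-1}\big)\Big).
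\]
This is negative for large $n$, because $\mu n=mP_n^{1/3}\to\infty$.

By Lemma \ref{profile} and Corollary \ref{rigid}, outside an event of probability $2e^{-n^c}$ we have on $R$
\[
Z-X-b_0-h-m/2=m\varphi+O\big(m\mu r^{-4}+mr^{-2}n^{-1/10}+n^{-2/15}\big)=mQ(\xi-\xi(p))+o(m).
\]
In particular $Z$ is within $o(m)$ of a deterministic function. With the same probability, so is any copy $\tilde Z$.

Suppose the asserted implication fails. Then $(Y-Z)(p)\ge m/3$, and the component of $p$ in $\{Y>Z\}\cap R$ does not meet $\partial R$. By linear interpolation, this component contains a point on an integer row where $Y-Z\ge m/3$. Lemma \ref{compare} with $\epsilon=e^{-n}$ gives $Y-Z\le\tilde Z-Z+\epsilon=o(m)$ at that point. So the implication fails with probability at most $Ce^{-n^c}$.

The same $Z$ works for all parameters within $n^{-10}$ of $(p,m,h)$. A union bound over polynomially many barriers completes the proof.
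\end{proof}

\begin{lemma}\label{loop}
There is an absolute constant $\kappa>0$ such that the following holds with probability tending to one. Let $\Omega$ be a component of $\{\omega>0\}$. Let $p\in\Omega$ satisfy $\eta\le\omega(p)\le r^5\mathfrak h$, and suppose the disc $B$ of radius $100$ around $p$ lies in $\mathcal W$. If $\omega\le(1+\kappa)\omega(p)$ on $\Omega\cap B$, then $\Omega\cap B$ contains a closed curve that winds around a unit disc.
\end{lemma}
\begin{proof}
Fix a finite $\frac1{20}$-net of unit vectors $e$, and put
\[
Q_e(\xi)=(100\,\xi\cdot e^\perp)^2-2(1+100\,\xi\cdot e)^2 .
\]
Then $\Delta Q_e<0$ and $Q_e(0)=-2$. On the unit disc, $Q_e\ge-C_0$ with $C_0=2\cdot101^2$. Let $\kappa=C_0^{-1001}$ and $h=(1+\kappa)\omega(p)$. We work on the event of Lemma \ref{barrier} for all the $Q_e$, with $m_0=\kappa\eta$.

Suppose $p'\in\Omega$ is within distance $90$ of $p$, and $\omega(p')\ge h-m$, where $\kappa\omega(p)\le m\le\omega(p)/C_0$. Lemma \ref{barrier} gives a path inside the unit disc around $p'$, from $p'$ to a point $p''$ on its boundary, along which
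\[
\omega>h+mQ_e(\xi-\xi(p'))\ge h-C_0m>0 .
\]
This path lies in $\Omega\cap B$. So $\omega\le h$ on it, and hence $Q_e(\xi-\xi(p'))<0$ on it. The path therefore stays in the cone around $e$ that is the component of the origin in $\{Q_e<0\}$. This forces $(\xi(p'')-\xi(p'))\cdot e\ge0.55$. In summary, we can take a unit step inside $\Omega$ with inner product at least $1/2$ with any prescribed unit vector, at the price of replacing $m$ by $C_0m$.

Start at $p$ with $m=\kappa\omega(p)$. Move a target in $200$ unit steps along the polygonal line with vertices
\[
(0,0),\quad(60,0),\quad(60,40),\quad(20,40),\quad(20,-20)
\]
relative to $p$. After each move, step towards the target until the distance to it is at most $2$. A step from distance $\ell\ge2$ lowers $\ell^2$ by at least $\ell-1\ge1$, so five steps per move suffice. After at most $1000$ steps we have a path in $\Omega$ that follows the polygonal line within distance $4$. Its first and last legs cross near $(20,0)$, and the resulting closed curve winds around the unit disc centered at $(40,20)$.
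\end{proof}

\subsection{Counting corridors}
Lemma \ref{loop} does not apply where $\omega$ is very large. We call a point \emph{tall} if $\omega\ge r^5\mathfrak h$ there.

\begin{lemma}\label{tall}
With probability tending to one, at most $Crn^2$ components of $\{\omega>0\}$ contain a tall point of $\mathcal W$.
\end{lemma}
\begin{proof}
Put $w=r^5\mathfrak h$ and $\ell=r^{-6}$, and work on the event of Corollary \ref{rigid} for $X$. By linear interpolation we may take the tall point $(k,t)$ on an integer row. Since $Y_{k-i}\ge Y_k$ and $x_{k-i}-x_k\le CiP_n^{-1/3}$, we have $\omega(k-i,t)\ge w/2$ for $0\le i\le cr^5n$. So each component being counted contains a point with $\omega\ge w/2$ on one of $Cr^{-5}$ deterministic rows in $[n/2,2n]$.

Fix such a row $k$ and a time interval of length $\ell$, and put $z=x_k+b_0+w/3$. Every point of the interval with $\omega\ge w/2$ has $Y_k\ge z$. Let $t_1$ and $t_2$ be the first and last times in the interval at which $Y_k\ge z$. They form a stopping domain, so we may resample the top $k$ curves on $[t_1,t_2]$. This is the strong Gibbs property \cite[Lemma 2.5]{CH}, whose proof is unaffected by the tilts.

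Remove the floor, lower all endpoints to $z$, and raise all tilts to $A_k$. By monotonicity and (S1), $Y_k$ dominates $z-A_k\ell^2$ plus the lowest of $k$ non-intersecting Brownian bridges from $0$ to $0$. That curve is the smallest eigenvalue of a Hermitian Brownian bridge, so it stays above $-C\sqrt{k\ell}$ except with probability $Ce^{-k}$. Since $\alpha<1/2<1-q$, our choice of $\varepsilon$ gives $\sqrt{k\ell}+A_k\ell^2=o(w)$. So $\omega>0$ on $\{k\}\times[t_1,t_2]$, and the interval accounts for at most one component. Summing over the $Cr^{-5}n^2/\ell$ intervals proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2} in case (b)]
Suppose \eqref{goal} fails. For large $n$, with positive probability the conclusions of Lemmas \ref{loop} and \ref{tall} hold, and that of Lemma \ref{corridors} holds with $L=n^2$.

In each of the $\rho n^2$ corridors, follow a path in $\{\omega>\eta\}$ from row $1$ to the boundary of the box $[1,n]\times[-1,n^2+1]$. On each of the two vertical sides, $\omega$ is piecewise linear, so each side meets at most $n$ corridors. Thus all but $2n$ corridors contain a point of $\{n\}\times[-1,n^2+1]$ with $\omega>\eta$.

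Start from this point. As long as the current point is not tall, move if possible to a point of the same corridor, within distance $100$, where $\omega$ is larger by a factor $1+\kappa$. This procedure stops after at most $C\log n$ moves, well inside $\mathcal W$. By Lemma \ref{loop}, the corridor then contains either a tall point, or a closed curve winding around a unit disc within distance $C\log n$ of $\{n\}\times[0,n^2]$.

The discs obtained from different corridors are disjoint. Otherwise two disjoint closed curves would wind around a common point. One would then enclose the other, which is impossible because corridors are unbounded. Comparing areas, there are at most $Cn^2\log n/(r\mathfrak t)$ discs. Therefore
\[
\rho n^2\le2n+Crn^2+\frac{Cn^2\log n}{r\mathfrak t}.
\]
Since $r=n^{-\varepsilon}$ and $r\mathfrak t\asymp n^{99\varepsilon}$, this fails for large $n$. So \eqref{goal} holds.
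\end{proof}

\section{Proof of Theorem \ref{T3}}\label{s6}
In this section $A_k=k^\alpha$ with $\alpha>1/2$, and $N+1$ runs over powers of $2$. Let $X^+$ and $X^-$ be the stationary $N$-curve ensembles with tilts $A_k-\frac12$ and $A_k+\frac12$ respectively. Put $x^\pm_k=\E X_k^\pm(0)$ and $d_k=x_k^+-x_k^-\ge0$. We first show that deep curves hardly feel this change of tilts.

\begin{lemma}\label{stiff}
There are $c,C,n_0$ depending only on $\alpha$ such that $d_n\le Cn^{-c}$ for all powers of two $n\in[n_0,N+1]$.
\end{lemma}
\begin{proof}
Let $2n\le N+1$ and $j=\lceil C(1+n^{1-\alpha})\rceil$, with $C$ so large that $A_k-A_{k-j}\ge2$ for $j<k\le2n$. Take $X^+,X^-$ independent, and put
\[
Z_k(t)=X^-_{k-j}(t)+d_{2n}+2n^{-1/4}+t^2/2\quad(j<k\le2n),\qquad Z_j=+\infty .
\]
By (S1), $Z$ has tilts $A_{k-j}+\frac32\le A_k-\frac12$.

We compare $X^+$ with $Z$ on $\ii{j+1,2n-1}\times(-n,n)$. By Corollary \ref{rigid}, with probability tending to one we have $Z_{2n}(t)\ge X^+_{2n}(t)+t^2/2$ for $|t|\le n$. By Lemma \ref{gaps} and Markov's inequality, with probability tending to one we also have $X_1^+(\pm n)\le X_{2n}^+(\pm n)+n^2/2$. On these events the boundary data are ordered. Monotonicity then gives a coupling with $X^+_n(0)\le Z_n(0)$ with probability at least $1/2$. Applying Corollary \ref{rigid} and Lemma \ref{gaps} again,
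\[
d_n\le d_{2n}+(x^-_{n-j}-x^-_n)+4n^{-1/4}\le d_{2n}+C(1+n^{1-\alpha})n^{-(1+\alpha)/3}+4n^{-1/4}.
\]
Since $\alpha>1/2$, we get $d_n\le d_{2n}+Cn^{-c}$. Now sum over dyadic scales, using $d_{N+1}=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
By Lemmas \ref{stiff} and \ref{gaps}, $d_k$ and $x_1^--x_k^-$ are bounded in $N$ for each $k$. Pass to a subsequence along which $x_{2^j}^--x_1^-\to z_j$ for all $j$. This choice does not involve $f$.

Given $f$, let $Y^N$ consist of $N$ ordered bridges on $[-T_N,T_N]$ with tilts $\vec A$, floor $f$, and endpoints $f(\pm T_N)+(N,\dots,1)$. By (S1), $\hat Y=Y^N-f$ has floor $0$ and tilts $A_k-f''\in[A_k-\frac12,A_k+\frac12]$. It therefore lies stochastically between the bridges of $X^-$ and $X^+$ with endpoints $(N,\dots,1)$. Choose $T_N$ so large that on $[-2N,2N]$ the means and standard deviations of these bridges are within $1/N$ of their stationary values. Then for $|t|\le2N$,
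\begin{equation}\label{close}
\E\big[|\hat Y_k(t)-x_k^-|\ \big|\ f\big]\le d_k+\sqrt{\Var X_k^+(0)}+\sqrt{\Var X_k^-(0)}+C/N .
\end{equation}

We next check that $\hat Y-x_1^-$ is tight, uniformly over time shifts in $[0,N]$. Condition on $f$. By Section \ref{s21}, its centered increments over $[s,t]$ have fourth moment at most $3|t-s|^2$. Summing \eqref{lang} over the top $k$ curves and using $p_k\ge0$ shows that
\[
t\longmapsto\sum_{i\le k}\E[\hat Y_i(t)\mid f]-\tfrac12(P_k+k)t^2
\]
is concave. By \eqref{close}, the means of $\hat Y_i-x_1^-$ are bounded uniformly in $N$ and $f$. So they are also uniformly Lipschitz on $[-3N/2,3N/2]$. Kolmogorov's criterion gives tightness.

Shift the pair $(Y^N-x_1^-,f)$ by a uniform time in $[0,N]$, and take a limit point $(Y,f)$. It is stationary, and $Y$ is an $\vec A$-ensemble by Lemma \ref{limit}. By \eqref{close}, Lemma \ref{stiff} and Proposition \ref{upper},
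\[
\E|Y_{2^j}(t)-z_j-f(t)|\le C2^{-cj}.
\]
The Borel--Cantelli lemma completes the proof.
\end{proof}

\begin{thebibliography}{CIW2}
\bibitem[AH]{AH} A. Aggarwal and J. Huang, \emph{Strong characterization for the Airy line ensemble}, arXiv:2308.11908.
\bibitem[BCG]{BCG} M. Basu Roy Chowdhury, P. Caputo and S. Ganguly, \emph{Characterizing Gibbs states for area-tilted Brownian lines}, arXiv:2310.06817.
\bibitem[Bor]{Bor} C. Borell, \emph{Diffusion equations and geometric inequalities}, Potential Anal. 12 (2000).
\bibitem[BL]{BL} H. J. Brascamp and E. H. Lieb, \emph{On extensions of the Brunn--Minkowski and Pr\'ekopa--Leindler theorems, including inequalities for log concave functions, and with an application to the diffusion equation}, J. Funct. Anal. 22 (1976).
\bibitem[CG]{CG} P. Caputo and S. Ganguly, \emph{Uniqueness, mixing, and optimal tails for Brownian line ensembles with geometric area tilt}, Probab. Math. Phys. 6 (2025).
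\bibitem[CIW1]{CIW1} P. Caputo, D. Ioffe and V. Wachtel, \emph{Confinement of Brownian polymers under geometric area tilts}, Electron. J. Probab. 24 (2019).
\bibitem[CIW2]{CIW2} P. Caputo, D. Ioffe and V. Wachtel, \emph{Tightness and line ensembles for Brownian polymers under geometric area tilts}, in Statistical Mechanics of Classical and Disordered Systems, Springer, 2019.
\bibitem[CH]{CH} I. Corwin and A. Hammond, \emph{Brownian Gibbs property for Airy line ensembles}, Invent. Math. 195 (2014).
\bibitem[DLZ]{DLZ} A. Dembo, E. Lubetzky and O. Zeitouni, \emph{On the limiting law of line ensembles of Brownian polymers with geometric area tilts}, Ann. Inst. Henri Poincar\'e Probab. Stat. 60 (2024).
\bibitem[DS]{DS} E. Dimitrov and C. Serio, \emph{Uniform convergence of Dyson Ferrari--Spohn diffusions to the Airy line ensemble}, arXiv preprint, May 2023.
\bibitem[FS]{FS} P. L. Ferrari and S. Shlosman, \emph{The Airy$_2$ process and the 3D Ising model}, arXiv:2209.14047.
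\bibitem[FuS]{FuS} T. Funaki and H. Spohn, \emph{Motion by mean curvature from the Ginzburg--Landau $\nabla\phi$ interface model}, Comm. Math. Phys. 185 (1997).
\bibitem[GW]{GW} S. Ganguly and V. Winstein, \emph{Correlation decay in area-tilted line ensembles}, arXiv:2608.05089.
\bibitem[HS]{HS} B. Helffer and J. Sj\"ostrand, \emph{On the correlation for Kac-like models in the convex case}, J. Stat. Phys. 74 (1994).
\bibitem[IVW]{IVW} D. Ioffe, Y. Velenik and V. Wachtel, \emph{Dyson Ferrari--Spohn diffusions and ordered walks under area tilts}, Probab. Theory Related Fields 170 (2018).
\bibitem[LZ]{LZ} T. Lyons and W. Zheng, \emph{A crossing estimate for the canonical process on a Dirichlet space and a tightness result}, Ast\'erisque 157--158 (1988).
\bibitem[PS]{PS} L. Pitaevskii and S. Stringari, \emph{Uncertainty principle, quantum fluctuations, and broken symmetries}, J. Low Temp. Phys. 85 (1991).
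\bibitem[Ser]{Ser} J. Serrin, \emph{On the Harnack inequality for linear elliptic equations}, J. Analyse Math. 4 (1956).
\bibitem[She]{She} S. Sheffield, \emph{Random surfaces}, Ast\'erisque 304 (2005).
\end{thebibliography}

\end{document}
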